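\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathbb I}
\newcommand{\PP}{\mathscr P}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\pp}{\partial}
\newcommand{\nn}{\nabla}
\newcommand{\vv}{\varepsilon}

\title{\bf Positive Bakry--\'Emery Curvature on Manifolds with Boundary and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every compact simply connected manifold of dimension at least $5$ is shown to carry a metric and a weight with positive Bakry--\'Emery curvature and convex (possibly empty) boundary. The same holds for any finite fundamental group once the dimension is large, whereas in each fixed dimension some finite groups are excluded. As applications, every smooth positive probability measure on such a manifold satisfies the Bakry--\'Emery criterion for a suitable metric, and a closed manifold has finite fundamental group if and only if its product with a sphere of large dimension admits positive Ricci curvature.
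\end{abstract}

\section{Introduction}

The criterion of Bakry and \'Emery \cite{BE} is a basic source of gradient estimates and log-Sobolev inequalities for diffusion semigroups. For a reflecting diffusion it requires positive curvature of the generator and convexity of the boundary. When these fail, one tries to restore them by changing the metric and the drift. Wang \cite{W11} did so with a conformal factor, which led to his modified curvature tensors. See \cite{CTT,CL} for later developments, and \cite{KM} for non-conformal changes of metric on convex sets. Behind this method lies the question of which manifolds allow the two conditions to be achieved at all. It is well known that the fundamental group has to be finite \cite{Li,Lott}. We show that in sufficiently high dimension there is no other obstruction, and that dimension $5$ is high enough for simply connected manifolds.

Let $M$ be a compact connected smooth manifold of dimension $d$, whose boundary $\pp M$ may be empty. Given a metric $g=\langle\cdot,\cdot\rangle$ and a smooth vector field $Z$, let $P_t$ be the Neumann semigroup of $L=\Delta+Z$, and put
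$$\Ric_Z:=\Ric-\nn Z,\qquad \II(X,Y):=-\langle\nn_XN,Y\rangle,\quad X,Y\in T\pp M,$$
where $N$ is the inward unit normal. The boundary is \emph{convex} if $\II\ge0$ and \emph{strictly convex} if $\II>0$. An empty boundary has both properties. The modified curvatures of \cite{W11} are
\begin{equation}\label{mod}
\Ric_Z^{\phi,p}:=\Ric_Z-\frac1p(\phi^pL\phi^{-p})\,g,\qquad \phi>0,\ p>0.
\end{equation}
When $Z=-\nn V$, the semigroup is symmetric for $\e^{-V}\dd x$, and we write $\Ric^V:=\Ric+\Hess_V$ instead of $\Ric_Z$. We call $(g,V)$ a \emph{positive pair} if $\Ric^V>0$. Define
$$\PP:=\{M:\ M\text{ carries a positive pair with convex boundary}\}.$$
For a finite group $G$, let $m(G)$ be the least positive dimension of a manifold in $\PP$ with fundamental group $G$. Our main result is the following.

\begin{thm}\label{T1}
Let $G$ be a finite group. Then $m(G)<\infty$, and every compact connected manifold $M$ with
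$$\pi_1(M)\cong G,\qquad \dim M\ge\max\{5,\,m(G)+2\}$$
belongs to $\PP$. In particular, $M\in\PP$ in each of the following cases:
\begin{enumerate}
\item[$(1)$] $M$ is simply connected and $d\ge5$;
\item[$(2)$] $\pi_1(M)$ is a finite cyclic group, or any finite group acting freely and isometrically on $S^3$, and $d\ge5$;
\item[$(3)$] $\pi_1(M)$ is isomorphic to a finite subgroup of $SU(j)$, $j\ge2$, and $d\ge j^2+1$.
\end{enumerate}
\end{thm}

The dimension has to depend on the group, even if non-gradient drifts are allowed.

\begin{thm}\label{T2}
Suppose that $\pp M$ is convex and $\Ric_Z>0$ for some smooth vector field $Z$. Then $\pi_1(M)$ is finite, and each of its non-trivial subgroups has a non-trivial complex representation of dimension at most $\e^{560d}$.
\end{thm}

For $j\ge6$, the smallest non-trivial representation of the alternating group $A_j$ has dimension $j-1$. Hence $m(A_j)\ge\frac1{560}\log(j-1)$. Every finite group is the fundamental group of a closed manifold of any given dimension $d\ge4$. So in each such dimension there are closed manifolds with finite fundamental group which do not belong to $\PP$.

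For diffusion semigroups the two theorems have the following consequence.

\begin{cor}\label{C1}
\begin{enumerate}
\item[$(1)$] Let $M$ be as in Theorem $\ref{T1}$ and let $\mu$ be a probability measure on $M$ with smooth positive density. There is a metric with convex boundary for which $\mu=\e^{-V}\dd x$ satisfies $\Ric^V\ge g$. In particular, for $L=\Delta-\nn V$ and $f\in C^1(M)$,
$$|\nn P_tf|\le\e^{-t}P_t|\nn f|,\qquad \mu(f^2\log f^2)\le\mu(f^2)\log\mu(f^2)+2\mu(|\nn f|^2).$$
\item[$(2)$] If $\pi_1(M)$ contains $A_j$ with $j>1+\e^{560d}$, then there are no $g$, $Z$ and $K>0$ such that $|\nn P_tf|\le\e^{-Kt}P_t|\nn f|$ for all $t>0$ and $f\in C^1(M)$.
\end{enumerate}
\end{cor}

For the unweighted Ricci curvature we obtain a stable converse to the theorem of Myers, with no restriction on the dimension of $M$.

\begin{cor}\label{C2}
A closed connected manifold $M$ has finite fundamental group if and only if $M\times S^q$ admits a metric of positive Ricci curvature for all sufficiently large $q$.
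\end{cor}

\paragraph{Remark.} (a) Wei and Wylie \cite{WW} asked whether a closed manifold with $\Ric^V>0$ always admits a metric with $\Ric>0$. By Theorem \ref{T1} this fails for every closed simply connected manifold of dimension at least $5$ that has no metric of positive scalar curvature. Examples are $K3\times K3$ and Hitchin's exotic spheres \cite{Lich,Hit}. For exotic spheres only Lemmas \ref{collar} and \ref{cap} below are needed, and we claim no priority for that special case.

(b) The closest earlier work known to us is that of Reiser and Tripaldi \cite{RT}. They proved that $\Ric^V>0$ is preserved by certain connected sums and by surgery along round totally geodesic spheres, and deduced that closed simply connected spin $5$-manifolds lie in $\PP$. Propositions \ref{attach} and \ref{remove} below allow surgery along any framed sphere of dimension at least $2$ and codimension at least $3$, with no geometric hypothesis. The passage from such local operations to a classification follows the pattern of Gromov and Lawson \cite{GL}. The use of a weight to create thin cones goes back to \cite{HNW,RT}.

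(c) For $Z=0$, Kapovitch and Wilking \cite{KW} proved a stronger restriction than Theorem \ref{T2}: the fundamental group has a nilpotent subgroup of index bounded in terms of $d$. The point of Theorem \ref{T2} is that its bound does not involve $Z$, so that volume comparison cannot be used.

(d) We do not settle the simply connected case in dimension $4$, nor in general the two dimensions $m(G)$ and $m(G)+1$. We also give no useful bound on the distortion between the constructed metric and a given one.

\medskip

Theorem \ref{T1} is proved in Section 2, whose main step is that membership in $\PP$ is unchanged when a handle of index at least $3$ is attached or removed. Theorem \ref{T2} is proved in Section 3, and the corollaries in Section 4.

\section{Proof of Theorem \ref{T1}}

The tensor $\Ric^V$ does not change when $g$ is multiplied by a constant or a constant is added to $V$. On a compact set its positivity is a $C^2$-open condition on $(g,V)$. We write $g_{S^n}$ for the unit round metric. For a warped product $g_B+a^2g_{S^n}$ and a function $V$ on $B$, the tensor $\Ric^V$ is block diagonal \cite[9.106]{Besse}. Its block on $B$ and its eigenvalue on $S^n$ are, respectively,
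\begin{equation}\label{warp}
\Ric_B^V-\frac na\Hess_a,\qquad
(n-1)\frac{1-|\nn a|^2}{a^2}-\frac{\Delta a-\langle\nn V,\nn a\rangle}a.
\end{equation}
For a metric $\dd t^2+h_t$ we have $\Hess_t=\frac12\pp_th_t$, which is also the second fundamental form of the boundary of $\{t\le c\}$.

\subsection{Convex boundaries}

We begin with four lemmas on the freedom available near the boundary.

\begin{lem}\label{corner}
Let $W$ be a compact manifold with a positive pair. Suppose that $\pp W$ is smooth and convex, or consists of two convex faces meeting orthogonally. Then $W$, with its corner rounded, has a positive pair with strictly convex boundary.
\end{lem}

\begin{proof}
We treat the case of two faces; the other case is simpler. Extend the faces slightly and let $\rho_1,\rho_2$ be the distances to them. Put $\log\phi=\vv(\chi(\rho_1)+\chi(\rho_2))$, where $0\le\chi'\le1$, $\chi'(0)=1$, and $\chi$ is constant outside a small neighbourhood of $0$. By orthogonality, $N\log\phi>0$ on both faces. As in \cite[Lemma 2.1]{W11}, the second fundamental form for $\phi^{-2}g$ is
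$$\phi^{-1}\big(\II+(N\log\phi)g\big)>0.$$
For small $\vv$ the pair $(\phi^{-2}g,V)$ is still positive.

Now let $\rho_i$ be the distances in the new metric. The function $\psi_i=\e^{-\rho_i}-1$ has positive Hessian near the $i$-th face. Take a smooth convex function $\kappa$ which equals $|s|$ outside a small interval around $0$. Near the corner put
$$\psi=\tfrac12\big(\psi_1+\psi_2+\kappa(\psi_1-\psi_2)\big).$$
Then $\dd\psi\ne0$ and
$$\Hess_\psi\ge\tfrac12(1+\kappa')\Hess_{\psi_1}+\tfrac12(1-\kappa')\Hess_{\psi_2}>0.$$
Thus $\{\psi\le0\}$ rounds the corner and has strictly convex boundary.
\end{proof}

The next lemma says that the geometry of a collar can be prescribed, provided its slices expand and the potential is large.

\begin{lem}\label{collar}
Let $W\in\PP$ with $\pp W\ne\emptyset$, and let $0<t_0<t_1<t_2$. Let $\hat g=\dd t^2+h_t$ be a metric on $\pp W\times[t_0,t_2]$ with $\pp_th_t>0$. For every sufficiently large $\Lambda$, there are a positive pair on $W$ and a collar $\pp W\times[t_1,t_2]$, with $\pp W=\{t=t_2\}$, on which the pair equals $(\hat g,\Lambda t^2)$.
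\end{lem}

\begin{proof}
By Lemma \ref{corner}, take a positive pair $(g_0,V_0)$ with $\II>0$. After a linear change of parameter, a thin geodesic collar is $\pp W\times[t_0,t_2]$ with
$$g_0=c^2\dd t^2+h^0_t,\qquad \pp_th^0_t>0.$$
Multiplying $g_0$ by a small constant, we may assume $h^0_t<h_t$. Fix $t_0<t'<t''<t_1$ and a non-decreasing smooth function $\chi$ which is $0$ for $t\le t'$ and $1$ for $t\ge t''$. Set $g=(1-\chi)g_0+\chi\hat g$. The $t$-derivative of the slice metric is
$$(1-\chi)\pp_th_t^0+\chi\,\pp_th_t+\chi'(h_t-h^0_t)>0.$$
So the Hessian of $t$ for $g$ is positive on $\ker\dd t$. Hence $\Hess_t+C\dd t^2>0$ on the collar for some $C>0$.

We construct a convex function of $t$. On $[t_0,t'']$ put $\psi'=\vv\e^{Ct}\zeta(t)$, where $\zeta$ is non-decreasing, vanishes near $t_0$, and equals $1$ on $[t',t'']$. Choose $\vv$ so that $\psi'(t'')<2t_1$. Continue $\psi$ smoothly to $[t'',t_2]$ with $\psi''>0$, and normalize it so that $\psi=t^2$ on $[t_1,t_2]$. Extend it by a constant to the rest of $W$.

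On $[t_0,t'']$ we have $\psi''\ge C\psi'$, so $\Hess_\psi\ge\psi'(\Hess_t+C\dd t^2)$. On $[t'',t_2]$ we have $\Hess_\psi=\psi''\dd t^2+\frac12\psi'\pp_th_t$. Therefore $\Hess_\psi\ge0$ on $W$, and $\Hess_\psi>0$ on the compact set $\{t\ge t'\}$.

Put $V=(1-\chi)V_0+\Lambda\psi$. Outside $\{t\ge t'\}$ we have $g=g_0$ and $\Ric^V\ge\Ric^{V_0}>0$. On $\{t\ge t'\}$ we have $\Ric^V>0$ as soon as $\Lambda$ is large.
\end{proof}

\begin{lem}\label{susp}
Let $W\in\PP$ have dimension $d\ge2$ and non-empty boundary. There are a positive pair on $W$ and a collar $\pp W\times[t_2,\pi/2]$, with $t_2>0$ and $\pp W=\{t=\pi/2\}$, on which
$$g=\dd t^2+\sin^2t\;h,\qquad V=\Lambda t^2,\qquad \Ric>0,$$
for some metric $h$ on $\pp W$ and some $\Lambda>0$. In particular, $g$ extends to a smooth metric on the double of $W$ which is invariant under the reflection.
\end{lem}

\begin{proof}
The metric $\hat g=\dd t^2+\sin^2t\;h$ has Ricci tensor
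$$(d-1)\dd t^2+\Ric_h+\big(\sin^2t-(d-2)\cos^2t\big)h.$$
After $h$ is multiplied by a large constant, this is positive on $[t_2,\pi/2]$ for some $t_2\in(0,\pi/2)$. Apply Lemma \ref{collar} to $\hat g$ with this $t_2$, and append $\pp W\times[t_2,\pi/2]$ with the pair $(\hat g,\Lambda t^2)$. On the appended part $\Ric>0$ and $\Hess_{t^2}\ge0$.
\end{proof}

\begin{lem}\label{bundle}
If $Q\in\PP$ and $E\to Q$ is a vector bundle, then the disc bundle of $E$, with its corner rounded, belongs to $\PP$.
\end{lem}

\begin{proof}
Let $(g,V)$ be a positive pair on $Q$ with convex boundary. Choose a fibre metric and a metric connection on $E$ which, over a geodesic collar, are pulled back from $\pp Q$. For the associated metric on $E$, the projection $\pi$ is a Riemannian submersion with flat totally geodesic fibres. Its O'Neill tensor at $v\in E$ is linear in $v$, so it vanishes along the zero section, together with its horizontal derivatives. By O'Neill's formulas \cite[9.36]{Besse}, the Ricci tensor along the zero section is $\Ric_Q\oplus0$.

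The gradient of $|v|^2/2$ generates the fibre dilations, so $\Hess_{|v|^2}$ is twice the vertical part of the metric. Thus the potential $V\circ\pi+|v|^2$ gives the tensor $\Ric_Q^V\oplus2\,\mathrm{Id}$ along the zero section, and a positive pair on $\{|v|\le\vv\}$ for small $\vv$. The face $\{|v|=\vv\}$ is convex because $\Hess_{|v|^2}\ge0$. The face over $\pp Q$ has second fundamental form $\pi^*\II\ge0$, by the choice of connection. The faces meet orthogonally, so Lemma \ref{corner} applies.
\end{proof}

\subsection{Attaching handles}

A cylinder over $S^n$ with $n\ge2$ can be closed off however fast the potential increases along it. The cap below imitates Bryant's steady soliton.

\begin{lem}\label{cap}
Let $n\ge2$ and $a_0,\Lambda>0$. The disc $D^{n+1}$ has a positive pair and a collar $S^n\times[2,3]$, with the boundary at $z=2$, on which
$$g=\dd z^2+a_0^2g_{S^n},\qquad V=\Lambda z^2.$$
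\end{lem}

\begin{proof}
For $g=\dd z^2+a(z)^2g_{S^n}$ and $V=V(z)$, the eigenvalues in \eqref{warp} are
$$\lambda_1=V''-\frac{na''}a,\qquad \lambda_2=(n-1)\frac{1-a'^2}{a^2}-\frac{a''}a+\frac{V'a'}a.$$
Extend $V=\Lambda z^2$ from $[2,3]$ to $[2,\infty)$ so that $V''>0$ and $0<V'\le w$ for some constant $w$. Take $0<\eta<\frac12\min\{1,\,a_0,\,(wa_0)^{-1}\}$. Let $a$ be concave, equal to $a_0$ on $[2,3]$, with $a'=-\eta$ for $z\ge4$. Then $a=\eta(z_1-z)$ on $[4,z_1]$ for some $z_1>4$. On $[2,z_1)$,
$$\lambda_1>0,\qquad \lambda_2\ge a^{-2}\big(\tfrac34-w\eta a_0\big)>0.$$

It remains to smooth the cone point at $z_1$. Fix a smooth concave function $A$ on $[0,\infty)$ such that $A(s)=\sin s$ near $0$, $A''<0$ on $(0,2)$, and $A(s)=\eta(s+c)$ for $s\ge2$, where $c>0$. For small $\vv$ put $s=z_1-c\vv-z$. On $0\le s\le2\vv$ replace $a$ by $\vv A(s/\vv)$, which agrees with $\eta(z_1-z)$ for $s\ge2\vv$. Also replace $V'$ by $\zeta(s/\vv)V'$, where $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. The new pair closes smoothly at $s=0$.

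On $s\le\vv$ we have $\lambda_1\ge c_1\vv^{-2}-C\vv^{-1}$, and on $s\ge\vv$ we still have $\lambda_1\ge V''>0$. The function $(n-1)(1-A'^2)/A^2-A''/A$ has a positive lower bound on $(0,2]$. Hence $\lambda_2\ge c_1\vv^{-2}-C\vv^{-1}$ on $s\le2\vv$. The constants $c_1,C>0$ do not depend on $\vv$, so the pair is positive for small $\vv$.
\end{proof}

\begin{prp}\label{attach}
Let $W\in\PP$, and let $W'$ be obtained from $W$ by attaching a handle of index $k$, where $3\le k\le d=\dim W$. Then $W'\in\PP$.
\end{prp}

\begin{proof}
Put $n=k-1\ge2$ and $l=d-k$. Write points of $\R^l\times\R$ as $(y,z)$, and let $t=(|y|^2+z^2)^{1/2}$. Identify the disc $D^l$ with the spherical cap $\Omega=\{t=1,\ z\ge-\frac12\}\subset S^l$, which is a point if $l=0$. The attaching map is then an embedding of $S^n\times\Omega$ in $\pp W$.

Choose a metric $h$ on $\pp W$ which equals $g_{S^n}+g_{S^l}$ on $S^n\times\Omega$. By Lemma \ref{collar}, for all large $\Lambda$ there is a positive pair on $W$ which equals $(\dd t^2+t^2h,\Lambda t^2)$ on a collar $\pp W\times[\frac12,1]$. Use polar coordinates in $\R^{l+1}$. The part of the collar over $S^n\times\Omega$ is then $S^n\times\{\frac12\le t\le1,\ z\ge-t/2\}$, with the pair
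\begin{equation}\label{finger}
g=a(t)^2g_{S^n}+\dd y^2+\dd z^2,\qquad V=\Lambda(|y|^2+z^2),
\end{equation}
where $a(t)=t$.

(a) We first extend $W$ by a half-cylinder. Extend $a$ to a smooth non-decreasing function which equals a constant $a_0$ for $t\ge2$. Choose a smooth concave non-decreasing function $\varrho$ on $[-\frac12,\infty)$ such that
\begin{itemize}
\item $\varrho(z)=\sqrt{1-z^2}$ for $z\le-\frac18$;
\item $\varrho(z)\ge\sqrt{1-z^2}$ for $z\le1$;
\item $\varrho$ is constant for $z\ge1$.
\end{itemize}
Set
$$U=\{(y,z):\ t\ge1,\ z\ge-\tfrac14,\ |y|\le\varrho(z)\},\qquad W^+=W\cup(S^n\times U).$$
Then $W^+$ is a manifold with smooth boundary, and \eqref{finger} extends the pair to it.

We check that the pair is positive on $S^n\times U$. By \eqref{warp}, the Euclidean block is $2\Lambda\,\mathrm{Id}-n\Hess_a/a$, which is positive for large $\Lambda$. The eigenvalue on $S^n$ is
$$\sigma(t)+\frac{2\Lambda ta'}a,\qquad \sigma:=(n-1)\frac{1-a'^2}{a^2}-\frac{a''+la'/t}a.$$
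Since $a'\ge0$, at a zero of $a'$ we also have $a''=0$, and so $\sigma>0$ there. Thus $a'>0$ on the compact set $\{t\ge1:\sigma(t)\le0\}$, and the eigenvalue is positive for large $\Lambda$. Fix such a $\Lambda$.

The new part of the boundary is $S^n\times\{|y|=\varrho(z)\}$, which is empty if $l=0$. It is convex in the Euclidean directions because $\varrho$ is concave. In the directions of $S^n$, the second fundamental form has the sign of the outward normal derivative of $a$. This is a non-negative multiple of $\varrho(z)-z\varrho'(z)\ge\varrho(0)>0$. Hence $\pp W^+$ is convex.

(b) The part $\{z\ge2\}$ of $S^n\times U$ is the weighted product of
$$\big(S^n\times[2,\infty),\ a_0^2g_{S^n}+\dd z^2,\ \Lambda z^2\big)\quad\text{and}\quad\big(\{|y|\le\varrho(1)\},\ \dd y^2,\ \Lambda|y|^2\big).$$
Replace the first factor by the disc of Lemma \ref{cap}. The pair remains smooth and positive, and the boundary remains smooth and convex. Radial projection identifies the section $\{z=2\}$ with $S^n$ times a concentric subdisc of $\Omega$, respecting the framing. So the resulting compact manifold is $W$ with $D^{n+1}\times D^l$ attached by the given map, that is, $W'$.
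\end{proof}

\subsection{Removing handles}

We now cut out a tube around a submanifold of codimension $k\ge3$. The boundary left by a thin tube is very concave. The following model turns it into a convex one.

\begin{lem}\label{model}
Let $k\ge3$, $l\ge0$, $d=k+l$ and $0<(d-2)\delta<\frac12$. There exist $r_*\in(0,1)$, an $O(k)$-invariant metric $\bar g$ on $\{\xi\in\R^k:|\xi|\ge r_*\}$, and a radial function $V_*$, with the following properties:
\begin{enumerate}
\item[$(1)$] $\bar g=|\xi|^{-2\delta}\dd\xi^2$ and $V_*=-(d-2)\delta\log|\xi|$ for $|\xi|\ge1$;
\item[$(2)$] for $g_*=\bar g+|\xi|^{-2\delta}\dd y^2$, the pair $(g_*,V_*)$ is positive on $\{|\xi|\ge r_*\}\times\R^l$, and the boundary is strictly convex.
\end{enumerate}
\end{lem}

\begin{proof}
Put $n=k-1$. Consider a metric $\dd s^2+a(s)^2g_{S^n}+b(s)^2\dd y^2$ and a potential $V(s)$, and let $w=\e^{-V}a^nb^l$. By the formulas for warped products, the eigenvalues of $\Ric^V$ in the three types of direction are
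$$-(\log w)''-n\Big(\frac{a'}a\Big)^2-l\Big(\frac{b'}b\Big)^2,\qquad
\frac{n-1}{a^2}-\frac1w\Big(\frac{wa'}a\Big)',\qquad
-\frac1w\Big(\frac{wb'}b\Big)'.$$
The last is absent if $l=0$. With $s=|\xi|^{1-\delta}/(1-\delta)$, the pair prescribed in (1) has
$$a=(1-\delta)s,\qquad b=c_1s^{-\beta},\qquad w=c_2s^\theta,\qquad\text{where }\ \beta=\frac\delta{1-\delta},\quad\theta=\frac{n-\delta}{1-\delta}.$$
We keep $b$ and $w$ and change $a$ for $s<s_0:=1/(1-\delta)$. The potential is then defined by $\e^{-V_*}=wa^{-n}b^{-l}$. Writing $\alpha=sa'/a$, the three eigenvalues multiplied by $s^2$ are
\begin{equation}\label{three}
\theta-n\alpha^2-l\beta^2,\qquad (n-1)\frac{s^2}{a^2}-s\alpha'-(\theta-1)\alpha,\qquad \beta(\theta-1).
\end{equation}
The third is positive. For $a=(1-\delta)s$, the first two equal
$$\beta(n-1-l\beta)\qquad\text{and}\qquad \frac{(n-1)\delta}{(1-\delta)^2}.$$
These are positive, since $l\beta<n-1$ is equivalent to $(d-2)\delta<n-1$. So there is $\eta\in(0,\frac12)$ with two properties. The first expression in \eqref{three} is positive whenever $|\alpha|\le1+\eta$. The second is positive if in addition $|s\alpha'|\le\eta$ and $a\le(1-\delta)s$.

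Choose $\alpha$ as a smooth function of $\log s$, as follows, with $s_1<\e^{-2}s_0$ to be fixed.
\begin{itemize}
\item For $s\ge s_0$, let $\alpha=1$.
\item As $s$ decreases from $s_0$ to $\e^{-2}s_0$, let $\alpha$ increase to $1+\eta$, with $|s\alpha'|\le\eta$.
\item On $[s_1,\e^{-2}s_0]$, let $\alpha=1+\eta$.
\item As $s$ decreases from $s_1$ to $s_*:=s_1/\e$, let $\alpha$ decrease to $-1$, with $|s\alpha'|\le3$.
\end{itemize}
The derivative of $\log(a/s)$ with respect to $\log s$ is $\alpha-1$. Hence $a\le(1-\delta)s$ for $s\ge s_1$, and the pair is positive there. Moreover $a/s\le Cs_1^\eta$ on $[s_*,s_1]$, with $C$ independent of $s_1$. For small $s_1$, the term $(n-1)s^2/a^2$ therefore makes the second expression in \eqref{three} positive on $[s_*,s_1]$ as well.

Finally, $a'(s_*)<0$ and $b'(s_*)<0$. Since $\pp_s$ is the inward normal, the boundary $\{s=s_*\}$ is strictly convex. We let $r_*$ be the radius corresponding to $s_*$.
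\end{proof}

A submanifold $\Sigma\subset W$ is called \emph{neat} if it is transverse to $\pp W$ and $\pp\Sigma=\Sigma\cap\pp W$.

\begin{prp}\label{remove}
Let $W\in\PP$, and let $\Sigma\subset W$ be a compact neat submanifold of codimension $k\ge3$ with trivial normal bundle. Then the complement of an open tubular neighbourhood of $\Sigma$, with its corner rounded, belongs to $\PP$.
\end{prp}

\begin{proof}
(a) We first arrange a symmetry which will keep $\pp W$ convex. If $\pp W\ne\emptyset$, take the pair $(g,V)$ of Lemma \ref{susp}. Extend $g$ to the double $\hat W$, so that it is invariant under the reflection $\tau$, and extend $V$ smoothly in any way. After an isotopy, $\Sigma$ is a product $\pp\Sigma\times\text{(interval)}$ near $\pp W$ in this collar. Its double $\hat\Sigma$ is then a smooth closed $\tau$-invariant submanifold, and its normal bundle has a $\tau$-invariant orthonormal frame. If $\pp W=\emptyset$, take any positive pair and put $\hat W=W$, $\hat\Sigma=\Sigma$, $\tau=\mathrm{id}$.

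The normal exponential map identifies a tube around $\hat\Sigma$ with $\hat\Sigma\times\{x\in\R^k:|x|<r_0\}$. Here $\tau$ acts on the first factor only, $W$ corresponds to $\Sigma\times\{|x|<r_0\}$, and $r=|x|$ is the distance to $\hat\Sigma$. If $g_\Sigma$ is the induced metric, the tensor
$$T:=g-g_\Sigma-\dd x^2$$
is smooth and vanishes at $x=0$. All metrics constructed below are $\tau$-invariant, so $\pp W$ stays totally geodesic. Curvature inequalities are claimed only on $W$.

(b) Next we gain curvature near $\Sigma$. For $\phi=\e^{-u}$, put $\tilde g=\phi^{-2}g$ and $\tilde V=V+(d-2)u$. The formulas for conformal changes \cite[1.159]{Besse} give, with $Z=-\nn V$ and $L=\Delta+Z$,
\begin{equation}\label{conf}
\begin{split}
\widetilde\Ric{}^{\tilde V}&=\Ric^V-(Lu)g-(d-2)\dd u\otimes\dd u-\dd u\otimes\dd V-\dd V\otimes\dd u\\
&\ge\Ric_Z^{\phi,d-2}-2|\nn u|\,|\nn V|\,g,
\end{split}
\end{equation}
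where $\Ric_Z^{\phi,d-2}=\Ric^V-(Lu+(d-2)|\nn u|^2)g$ is the modified curvature \eqref{mod}.

We have $|\nn r|=1$ and $\Delta\log r=(k-2)r^{-2}+O(r^{-1})$. So for $u=-\delta\log r$ and small $r$, \eqref{conf} yields
$$\widetilde\Ric{}^{\tilde V}\ge\Ric^V+\frac\delta{r^2}\big(k-2-(d-2)\delta-Cr\big)g,$$
with $C$ independent of $\delta$. Fix a small $r_1<r_0$ with $Cr_1\le\frac12$, and a cut-off function $\chi$ supported in $[0,r_0)$ and equal to $1$ on $[0,r_1]$. Take $u=-\delta\chi(r)\log r$. If $(d-2)\delta<\frac12$, the pair $(\tilde g,\tilde V)$ is positive on $\{0<r\le r_1\}$. On the rest of $W\setminus\Sigma$ it tends to $(g,V)$ in $C^2$ as $\delta\to0$. We fix $\delta$ so small that it is positive on all of $W\setminus\Sigma$.

(c) We insert the model of Lemma \ref{model} at a small scale $\vv<r_1/3$. Let $\xi=x/\vv$, and let $\zeta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. On $\{r_*\le|\xi|\le3\}$ define
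\begin{align*}
g_\vv&=\vv^{2-2\delta}\big(\bar g(\xi)+|\xi|^{-2\delta}\vv^{-2}g_\Sigma\big)+\zeta(|\xi|)\,r^{-2\delta}T,\\
V_\vv&=V+V_*(\xi)-(d-2)\delta\log\vv.
\end{align*}
For $|\xi|\ge2$ this pair equals $(\tilde g,\tilde V)$. It therefore extends by $(\tilde g,\tilde V)$ to $W_\vv:=W\setminus\{r<\vv r_*\}$.

Around any point of $\Sigma$ use normal coordinates on $\hat\Sigma$ divided by $\vv$, together with $\xi$. In these coordinates $\vv^{-2}g_\Sigma$ tends in $C^2$ to the flat metric. The tensor $\vv^{-2}T$ and the function $V$ minus a constant are $O(\vv)$ in $C^2$. Hence, up to an additive constant in the potential,
$$(\vv^{2\delta-2}g_\vv,\,V_\vv)\longrightarrow(g_*,V_*)\qquad\text{in }C^2\text{ on }\{r_*\le|\xi|\le3\},$$
locally in the coordinates on $\hat\Sigma$ and uniformly in the base point. For small $\vv$ the pair is thus positive on $W_\vv$, and the face $\{r=\vv r_*\}$ is strictly convex. This face is $\tau$-invariant, so it is orthogonal to the totally geodesic face in $\pp W$ wherever the two meet. Lemma \ref{corner} completes the proof.
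\end{proof}

The cocore of a handle of index $k$ is a neat disc of codimension $k$, and deleting a tubular neighbourhood of it removes the handle. So Propositions \ref{attach} and \ref{remove} give
\begin{equation}\label{inv}
W\in\PP\iff W\cup(\text{a handle of index}\ge3)\in\PP.
\end{equation}

\subsection{From handles to the fundamental group}

Besides general position and the usual handle calculus, we use two results from differential topology.

\paragraph{(H)} (Hirsch \cite{Hir}) \emph{If $\dim Q<\dim M$, a map from $Q$ to the interior of $M$ which is covered by a bundle monomorphism $TQ\to TM$ is homotopic to an immersion.}

\paragraph{(W)} (Wall \cite[Theorem 3]{Wall}) \emph{Let $C$ be a compact connected manifold of dimension at least $5$, and let $\pp_-C$ be a boundary component such that $\pi_1(\pp_-C)\to\pi_1(C)$ is an isomorphism. Then $C$ is obtained from $\pp_-C\times[0,1]$ by attaching handles of index at least $2$.}

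\begin{proof}[Proof of Theorem \ref{T1}]
Every finite group $G$ embeds in some $SU(j)$ with $j\ge2$. The quotient $SU(j)/G$ has positive Ricci curvature and fundamental group $G$, so $m(G)\le j^2-1$. If $G$ acts freely and isometrically on $S^3$, then $m(G)\le3$. Thus (1)--(3) follow from the general assertion, which we now prove. Let $\pi_1(M)\cong G$ and $d=\dim M\ge\max\{5,m(G)+2\}$.

(a) Taking a product with a disc if necessary (Lemma \ref{bundle}), we find a manifold in $\PP$ of dimension $d-2\ge3$ with fundamental group $G$. Give it a handle decomposition ordered by index, and let $Q$ be the union of the handles of index at most $2$. Then $\pi_1(Q)\cong G$, and $Q\in\PP$ by \eqref{inv}.

For $j\ge0$, let $Q_j$ be a boundary connected sum of $Q$ with $j$ copies of $S^2\times D^{d-4}$. It is obtained from $Q$ by attaching $j$ trivial $2$-handles, and these can be cancelled by $3$-handles. So \eqref{inv} also gives $Q_j\in\PP$.

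(b) Since $Q$ has the homotopy type of a $2$-complex, there is a map from $Q$ to the interior of $M$ inducing an isomorphism on $\pi_1$. The Stiefel manifold of $(d-2)$-frames in $\R^d$ is simply connected, so this map is covered by a monomorphism $TQ\to TM$. By (H) we may take it to be an immersion.

As $d\ge5$, a small perturbation makes the immersion injective on a $2$-dimensional spine of $Q$. It is then an embedding near the spine, and $Q$ can be isotoped into any neighbourhood of the spine. We obtain an embedding of $Q$ in the interior of $M$. Let $W$ be its normal $D^2$-bundle, with the corner rounded. Then $W$ is a codimension zero submanifold of $M$ built from handles of index at most $2$, and $\pi_1(W)\to\pi_1(M)$ is an isomorphism.

(c) Let $C$ be the closure of $M\setminus W$. Turning the handles of $W$ upside down, we see that $W$ is obtained from a collar of $\pp W$, and $M$ from $C$, by attaching handles of index at least $d-2\ge3$. Hence $\pp W$ and $C$ are connected, and the inclusions identify the fundamental groups of $\pp W$, $W$, $C$ and $M$. By (W), the manifold $M$ is obtained from $W$ by attaching $j$ handles of index $2$, for some $j\ge0$, followed by handles of index at least $3$.

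The attaching circles of the $2$-handles are null-homotopic in $M$, hence in $\pp W$. Since $\dim\pp W\ge4$, they are isotopic to standard circles in disjoint balls. Therefore the union $W'$ of $W$ and the $2$-handles is a boundary connected sum of $W$ with $j$ linear $D^{d-2}$-bundles over $S^2$. The map $\pi_1(SO(2))\to\pi_1(SO(d-2))$ is onto, so each of these is a linear $D^2$-bundle over $S^2\times D^{d-4}$. Consequently $W'$ is a linear $D^2$-bundle over some $Q_j$ as in (a).

By Lemma \ref{bundle}, $W'\in\PP$. Applying Proposition \ref{attach} to the remaining handles, we conclude that $M\in\PP$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $\rho$ denote the Riemannian distance. If the boundary is strictly convex, shortest curves are geodesics which can meet the boundary only at their endpoints. The following lemma is Bamler's concentration estimate for super Ricci flows \cite{Bam}, adapted to reflecting diffusions. Its constant does not depend on $Z$.

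\begin{lem}\label{var}
Let $M$ be compact with strictly convex boundary and $\Ric_Z\ge0$. Put $H=\frac{\pi^2}2(d-1)+4$. Then for $t>0$ and $x,y\in M$,
$$u(t,x,y):=\iint\rho(x',y')^2\,P_t(x,\dd x')\,P_t(y,\dd y')\le\rho(x,y)^2+Ht.$$
\end{lem}

\begin{proof}
We first show that at every pair of interior points, $\rho^2$ is touched from above by a smooth function $F$ with
\begin{equation}\label{bar}
(L_x+L_y)F\le H\qquad\text{at that pair}.
\end{equation}
On the diagonal take $F=\rho^2$, for which the left side is $4d\le H$. If $x\ne y$, let $\gamma:[0,\rho]\to M$ be a minimal geodesic from $x$ to $y$. Extend displacements of $x$ and of $y$ along $\gamma$ by parallel transport, multiplied by $\cos(\pi s/2\rho)$ and $\sin(\pi s/2\rho)$ respectively, and apply the exponential map. The length $\ell$ of the resulting curve is a smooth function of the endpoints which touches $\rho$ from above. The first and second variation formulas give, at $(x,y)$,
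$$(\Delta_x+\Delta_y)\ell=\frac{\pi^2(d-1)}{4\rho}-\int_0^\rho\Ric(\dot\gamma,\dot\gamma)\,\dd s,\qquad
(Z_x+Z_y)\ell=\int_0^\rho\langle\nn_{\dot\gamma}Z,\dot\gamma\rangle\,\dd s,$$
and $|\nn_x\ell|=|\nn_y\ell|=1$. Since $\Ric_Z\ge0$, the function $F=\ell^2$ satisfies \eqref{bar}.

Choose $\psi\in C^\infty(M)$ with $N\psi>0$ on $\pp M$, and let $C>2\|L\psi\|_\infty$. For $\vv,T>0$ consider
$$v=u-\rho^2-Ht+\vv\big(\psi(x)+\psi(y)-Ct\big)\qquad\text{on }[0,T]\times M\times M.$$
Suppose that $v$ attains its maximum at a point with $t>0$. Then $x\notin\pp M$. Indeed, at a boundary point we have $N_xu=0$ and $N\psi>0$, while by the first variation formula the upper derivative of $\rho(\cdot,y)^2$ along $N$ is non-positive. In the same way $y\notin\pp M$. So \eqref{bar} applies, and since $\pp_tu=(L_x+L_y)u$,
$$0\le\pp_tv=(L_x+L_y)u-H-\vv C\le\vv\big(2\|L\psi\|_\infty-C\big)<0.$$
This contradiction shows that the maximum is attained at $t=0$. Letting $\vv\to0$ proves the lemma.
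\end{proof}

We need two further results. The first is the log-Harnack inequality \cite{W10}, which is \cite[Corollary 1.2(2)]{W11} with $\phi\equiv1$. If $M$ is compact, $\pp M$ is convex and $\Ric_Z\ge0$, then for bounded measurable $f\ge1$,
\begin{equation}\label{LH}
P_t\log f(y)\le\log P_tf(x)+\frac{\rho(x,y)^2}{4t}.
\end{equation}
The second is due to Gowers \cite{Gow}, in the form given by Nikolov and Pyber \cite{NP}. If every non-trivial complex representation of a finite group $G$ has dimension at least $k$, and $A\subset G$, then
\begin{equation}\label{GNP}
|A|>k^{-1/3}|G|\quad\Longrightarrow\quad A\cdot A\cdot A=G.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
By the small conformal change in the proof of Lemma \ref{corner}, we may assume that $\pp M$ is strictly convex and $\Ric_Z\ge Kg$ with $K>0$. Lift $g$ and $Z$ to the universal cover $\tilde M$.

(a) The finiteness of $\pi_1(M)$ is standard. Let $\gamma$ be a minimal geodesic of length $\rho>2$ between interior points of $\tilde M$. Use the second variation formula with a test function which equals $1$ on $[1,\rho-1]$ and falls linearly to $0$ at both ends. This gives
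$$K\rho\le\int_0^\rho\Ric_Z(\dot\gamma,\dot\gamma)\,\dd s\le2(d-1)+2\|\Ric\|_\infty+2\|Z\|_\infty.$$
So $\tilde M$ is compact and $\pi_1(M)$ is finite.

(b) Let $G$ be a non-trivial subgroup of $\pi_1(M)$, and let $k$ be the least dimension of its non-trivial complex representations. The group acts freely on $\tilde M$, preserving $\rho$ and $P_t$. Hence
$$r:=\min_{y\in\tilde M}\max_{h\in G}\rho(y,hy)>0.$$
Let $x$ attain the minimum. Put $t=r^2/(74H)$ and $\nu=P_t(x,\cdot)$. By Lemma \ref{var} there is $z\in\tilde M$ with $\int\rho(z,\cdot)^2\dd\nu\le Ht$. The closed ball $B$ with centre $z$ and radius $\sqrt{2Ht}=r/\sqrt{37}$ therefore has $\nu(B)\ge\frac12$.

Fix $h\in G$. We have $P_t(hx,hB)=\nu(B)\ge\frac12$, and $\nu(hB)>0$ by positivity of the heat kernel. Apply \eqref{LH} with $y=hx$ and $f=1+1_{hB}/\nu(hB)$. Since $\rho(x,hx)\le r$, we get
$$\frac12\log\frac1{\nu(hB)}\le\log2+\frac{r^2}{4t},\qquad\text{that is,}\qquad \nu(hB)\ge\tfrac14\e^{-37H}.$$
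Let $A=\{h\in G:\rho(z,hz)\le2r/\sqrt{37}\}$. If $h_1B$ and $h_2B$ intersect, then $h_1^{-1}h_2\in A$. So each point lies in at most $|A|$ of the sets $hB$, and
$$|A|\ge\sum_{h\in G}\nu(hB)\ge\tfrac14\e^{-37H}|G|.$$

If $A\cdot A\cdot A=G$, then $\rho(z,hz)\le6r/\sqrt{37}<r$ for every $h\in G$, contrary to the definition of $r$. Hence \eqref{GNP} gives $k^{1/3}\le|G|/|A|\le4\e^{37H}$. As $H\le5d$, we conclude that $k\le64\,\e^{555d}\le\e^{560d}$.
\end{proof}

\section{Proofs of Corollaries \ref{C1} and \ref{C2}}

\begin{proof}[Proof of Corollary \ref{C1}]
(1) By Theorem \ref{T1}, there is a positive pair $(g_0,V_0)$ with convex boundary. After scaling $g_0$ and adding a constant to $V_0$, we have $\Ric^{V_0}\ge g_0$, and the weighted measure $\mu_0$ has total mass $1$. By Moser's theorem, any two smooth positive densities of equal mass on a compact connected manifold, with or without boundary, are related by a diffeomorphism \cite{BMPR}. Pull the pair back by a diffeomorphism which pulls $\mu_0$ back to $\mu$. The two inequalities are then Theorem 1.1 and Corollary 1.3(1) of \cite{W11} with $\phi\equiv1$.

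(2) By \cite[Proposition 2.4]{W11} with $\phi\equiv1$, the gradient estimate on a compact manifold implies $\Ric_Z\ge Kg$ and $\II\ge0$. This contradicts Theorem \ref{T2}.
\end{proof}

For Corollary \ref{C2} we realize the weight by a warped sphere factor, following Lott \cite{Lott}, and close up the boundary in the manner of Sha and Yang \cite{SY}.

\begin{proof}[Proof of Corollary \ref{C2}]
If $M\times S^q$ has positive Ricci curvature, then $\pi_1(M)$ is finite by the theorem of Myers. Conversely, let $\pi_1(M)$ be finite. By Theorem \ref{T1}, $W=M\times D^j$ belongs to $\PP$ for some $j\ge1$ with $\dim W\ge5$. Take the pair $(g,V)$ and the collar $\pp W\times[t_2,\pi/2]$ of Lemma \ref{susp}.

Put $a=\vv\e^{-V/n}$. For all large $n$,
$$\Ric-\frac na\Hess_a=\Ric^V-\frac1n\dd V\otimes\dd V>0\qquad\text{on }W.$$
Also, for large $n$, the function $a=\vv\e^{-\Lambda t^2/n}$ is decreasing and concave on the collar, and $|a'(t_2)|<a(t_2)/(\pi/2-t_2)$. Fix such an $n$. By \eqref{warp}, for small $\vv$ the metric $g+a^2g_{S^n}$ on $W\times S^n$ has positive Ricci curvature, and
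$$-1<-\frac{a(t_2)}{\pi/2-t_2}<a'(t_2)<0.$$
These inequalities allow us to redefine $a$ on $(t_2,\pi/2]$ so that it stays smooth and concave and equals $\pi/2-t$ near $\pi/2$. Since $\sin t$ is even about $\pi/2$, the metric $g+a^2g_{S^n}$ then defines a smooth metric on
$$(W\times S^n)\cup(\pp W\times D^{n+1})=\pp(W\times D^{n+1})\cong M\times S^{j+n}.$$

It remains to check the curvature on the collar. There $-1\le a'<0$ and
$$\Hess_a=a''\dd t^2+a'\sin t\cos t\;h\le0.$$
By \eqref{warp}, the block on $W$ is at least the Ricci tensor of $g$, which is positive on the closed collar. The eigenvalue on $S^n$ is at least
$$-\frac{\Delta a}a\ge(\dim W-1)\frac{|a'|\cot t}a.$$
The right side is positive on $[t_2,\pi/2)$ and tends to $\dim W-1$ as $t\to\pi/2$. So the Ricci curvature is bounded below by a positive constant on the collar, and by continuity also at $t=\pi/2$. Thus $M\times S^{j+n}$ has positive Ricci curvature for every large $n$.
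\end{proof}

\begin{thebibliography}{99}

\bibitem{BE} D. Bakry, M. \'Emery, \emph{Diffusions hypercontractives,} S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{Bam} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background,} arXiv:2008.07093.

\bibitem{Besse} A. L. Besse, \emph{Einstein Manifolds,} Springer, Berlin, 1987.

\bibitem{BMPR} M. Bruveris, P. W. Michor, A. Parusi\'nski, A. Rainer, \emph{Moser's theorem on manifolds with corners,} Proc. Amer. Math. Soc. 146(2018), 4889--4897.

\bibitem{CL} L.-J. Cheng, F.-Y. Lin, \emph{Gradient estimates for Neumann semigroups on manifolds with boundary under unbounded curvature conditions,} arXiv:2606.31491.

\bibitem{CTT} L.-J. Cheng, A. Thalmaier, J. Thompson, \emph{Functional inequalities on manifolds with non-convex boundary,} Sci. China Math. 61(2018), 1421--1436.

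\bibitem{Gow} W. T. Gowers, \emph{Quasirandom groups,} Combin. Probab. Comput. 17(2008), 363--387.

\bibitem{GL} M. Gromov, H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature,} Ann. of Math. 111(1980), 423--434.

\bibitem{Hir} M. W. Hirsch, \emph{Immersions of manifolds,} Trans. Amer. Math. Soc. 93(1959), 242--276.

\bibitem{Hit} N. Hitchin, \emph{Harmonic spinors,} Adv. Math. 14(1974), 1--55.

\bibitem{HNW} E. Hupp, A. Naber, K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure,} Geom. Topol. 29(2025).

\bibitem{KW} V. Kapovitch, B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below,} arXiv:1105.5955.

\bibitem{KM} A. V. Kolesnikov, E. Milman, \emph{Riemannian metrics on convex sets with applications to Poincar\'e and log-Sobolev inequalities,} Calc. Var. Partial Differential Equations 55(2016), Art. 77.

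\bibitem{Li} X.-M. Li, \emph{On extensions of Myers' theorem,} Bull. London Math. Soc. 27(1995), 392--396.

\bibitem{Lich} A. Lichnerowicz, \emph{Spineurs harmoniques,} C. R. Acad. Sci. Paris 257(1963), 7--9.

\bibitem{Lott} J. Lott, \emph{Some geometric properties of the Bakry-\'Emery-Ricci tensor,} Comment. Math. Helv. 78(2003), 865--883.

\bibitem{NP} N. Nikolov, L. Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem,} J. Eur. Math. Soc. 13(2011), 1063--1077.

\bibitem{RT} P. Reiser, F. Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature,} arXiv preprint, 2024.

\bibitem{SY} J.-P. Sha, D. Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$,} J. Differential Geom. 33(1991), 127--137.

\bibitem{Wall} C. T. C. Wall, \emph{Geometrical connectivity I,} J. London Math. Soc. (2) 3(1971), 597--604.

\bibitem{W10} F.-Y. Wang, \emph{Harnack inequalities on manifolds with boundary and applications,} J. Math. Pures Appl. 94(2010), 304--321.

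\bibitem{W11} F.-Y. Wang, \emph{Modified curvatures on manifolds with boundary and applications,} arXiv:1102.3552.

\bibitem{WW} G. Wei, W. Wylie, \emph{Comparison geometry for the Bakry-Emery Ricci tensor,} J. Differential Geom. 83(2009), 377--405.

\end{thebibliography}

\end{document}
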